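\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Mixed Adjugates and the Sharp Variance Bound\\ in the Kadison--Singer Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

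\begin{abstract}
We prove a sharp variance form of the theorem of Marcus, Spielman and Srivastava. Let $v_1,\dots,v_m$ be independent, finitely supported random vectors whose covariance matrices $A_i$ have trace at most $\epsilon$, and let $\sigma^2=\|\sum_i(\Tr(A_i)A_i-A_i^2)\|$. Then some outcome of $\sum_i v_iv_i^*$ exceeds its mean by at most $2\sigma+\epsilon$, and some outcome falls below its mean by at most $2\sigma$. Both bounds are optimal for all $\sigma,\epsilon>0$. We also determine the best bound in Weaver's $r$-partition problem, for vectors of squared norm at most $\delta$, to within $2\delta^{3/2}/\sqrt r$.

The proofs rest on a Hodge--Riemann inequality for a matrix-valued polynomial that we call the ``mixed adjugate''.
\end{abstract}

\section{Introduction}

In 2013, Marcus, Spielman and Srivastava answered the question of Kadison and Singer \cite{KS} on extensions of pure states. They deduced the answer from the following statement about random matrices.

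\begin{theorem}[Theorem 1.4 of \cite{MSS}]\label{thm:mss}
Let $v_1,\dots,v_m$ be independent, finitely supported random vectors in $\C^d$ with $\sum_i\E v_iv_i^*=I$ and $\E\|v_i\|^2\le\epsilon$ for all $i$. Then $\|\sum_i v_iv_i^*\|\le(1+\sqrt\epsilon)^2$ with positive probability.
\end{theorem}

The link is a partition problem of Weaver \cite{Weaver}. Let $\kappa_r(\delta)$ be the least number $\kappa$ such that, in every dimension, every finite family of vectors with $\sum_i u_iu_i^*=I$ and $\|u_i\|^2\le\delta$ has a partition $S_1,\dots,S_r$ with $\|\sum_{i\in S_k}u_iu_i^*\|\le\kappa$ for all $k$. Theorem~\ref{thm:mss} gives $\kappa_r(\delta)\le(1/\sqrt r+\sqrt\delta)^2$. Bownik, Casazza, Marcus and Speegle \cite{BCMS} improved this for $r=2$, and Leake and Ravichandran \cite{LR} extended their bound to
\begin{equation}\label{eq:LR}
\kappa_r(\delta)\le\left(\sqrt{\frac1r-\frac{\delta}{r-1}}+\sqrt\delta\right)^2
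\qquad\text{for }\delta\le(1-1/r)^2 .
\end{equation}
Summands of higher rank were treated by Cohen \cite{Cohen}, Br\"and\'en \cite{Branden}, and Xu, Xu and Zhu \cite{XuXuZhu}. For signed sums of rank-one matrices, Kyng, Luh and Song \cite{KLS} obtained a bound of four standard deviations, which Xie, Xu and Zhu \cite{XieXuZhu} reduced to three. Polynomial-time algorithms, with larger constants, were found recently by Ezeunala and Jiang \cite{EJ}, Kathuria \cite{Kathuria}, and Jadbabaie, Saberi and Sra \cite{JSS}, among others.

The bound in Theorem~\ref{thm:mss} does not depend on how much the $v_i$ actually fluctuate. Our main theorem gives the optimal dependence on the variance, and it does not assume isotropy. It is proved in Section~\ref{sec:barrier}.

\begin{theorem}\label{thm:main}
Let $v_1,\dots,v_m$ be independent, finitely supported random vectors in $\C^d$. Put $A_i=\E v_iv_i^*$ and $X=\sum_iv_iv_i^*$, and let $\sigma>0$ satisfy
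\begin{equation}\label{eq:var}
\sum_{i=1}^m\left(\Tr(A_i)A_i-A_i^2\right)\preceq\sigma^2I .
\end{equation}
\begin{enumerate}
\item[(a)] If $\E\|v_i\|^2\le\epsilon$ for all $i$, then
\[
\PP\left[X\preceq\E X+(2\sigma+\epsilon)I\right]>0 .
\]
\item[(b)] Without any assumption on the norms,
\[
\PP\left[X\succeq\E X-2\sigma I\right]>0 .
\]
\end{enumerate}
\end{theorem}

Under the hypotheses of Theorem~\ref{thm:mss}, the left side of \eqref{eq:var} is at most $\epsilon I-\sum_iA_i^2$, and $\sum_iA_i^2$ is positive definite. So we may take $\sigma<\sqrt\epsilon$, and the bound $1+2\sigma+\epsilon$ of part (a) is smaller than $(1+\sqrt\epsilon)^2$ in every instance. We show in Section~\ref{sec:lower} that neither $2\sigma+\epsilon$ nor $2\sigma$ can be decreased, for any $\sigma,\epsilon>0$. Part (a) remains optimal under the restriction $\E X=I$, in the whole range $0<\sigma^2\le\epsilon$.

When each $\|v_i\|$ is constant, the left side of \eqref{eq:var} equals $\E(X-\E X)^2$. By reweighting the distributions, we can use this variance whenever the norms are bounded.

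\begin{corollary}\label{cor:bernstein}
Let $v_1,\dots,v_m$ be independent, finitely supported random vectors with $\|v_i\|^2\le\epsilon$ almost surely, and let $X=\sum_iv_iv_i^*$. If $\sigma>0$ and $\E(X-\E X)^2\preceq\sigma^2I$, then
\[
\PP\left[X\preceq\E X+(2\sigma+\epsilon)I\right]>0 .
\]
\end{corollary}

In this setting the matrix Bernstein inequality \cite{Tropp} bounds the deviation of a typical outcome by $O(\sigma\sqrt{\log d}+\epsilon\log d)$. Corollary~\ref{cor:bernstein} says that the upper deviation of some outcome has no logarithms. Its constants are those of Voiculescu's inequality for sums of freely independent variables \cite{Voiculescu}.

Applied to a random partition, Theorem~\ref{thm:main} lowers the coefficient of $\sqrt\delta$ in the bounds above from $2/\sqrt r$ to $2\sqrt{r-1}/r$. Using the symmetry between the parts, we also obtain the correct coefficient of $\delta$.

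\begin{theorem}\label{thm:partition}
For every integer $r\ge2$ and every $0<\delta\le1-1/r$,
\[
\frac1r+\frac2r\sqrt{(r-1)\delta(1-\delta)}+\frac{r-2}r\,\delta
\;\le\;\kappa_r(\delta)\;\le\;
\frac1r+\frac2r\sqrt{(r-1)\delta}+\frac{r-2}r\,\delta .
\]
\end{theorem}

The two sides differ by at most $2\delta^{3/2}/\sqrt r$. The lower bound is the value predicted by free probability, and its proof in Section~\ref{sec:lower} is standard. The upper bound is proved in Section~\ref{sec:partition}. It is always smaller than the bound of \cite{MSS}, and it is smaller than \eqref{eq:LR} at least when $\delta<(r-1)/r^2$.

\section{Overview}

As in \cite{MSS}, the method of interlacing families reduces our theorems to bounds on the extreme roots of an expected characteristic polynomial. Our contribution is a new way of bounding these roots.

The argument of \cite{MSS} introduces the random vectors one at a time and follows one scalar barrier function for each. We keep all of the vectors from the start and follow a single matrix, the expected adjugate divided by the expected determinant. Call it $G$. For deterministic vectors $G$ is a resolvent. In free probability the analogous matrix solves a matrix Dyson equation, from which the edges of the spectrum can be read off \cite{Lehner,HT,BBvH}. Lehner's formula for these edges, which also underlies the potential in \cite{Kathuria}, is the model for our bounds. We prove that $G$ satisfies a Dyson \emph{inequality}, with no error term.

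The inequality comes from averaging the identity $M\adj(M)=\det(M)I$ and differentiating it once. This leaves a term involving the second derivatives of the expected adjugate, and we need to know its sign. In Section~\ref{sec:adjugate} we show that a Hermitian form built from these derivatives has only $d$ positive eigenvalues. For covariance matrices of rank one this is a direct computation. The general case follows by merging matrices two at a time.

In Section~\ref{sec:barrier} we derive the Dyson inequality and show that it keeps $G$ bounded as we move towards the roots, until we reach the claimed bound. Since $G$ blows up at a root, this proves Theorem~\ref{thm:main}.

\section{Preliminaries}

We write $\mathcal H_d$ for the real vector space of $d\times d$ Hermitian matrices, and $A\preceq B$ when $B-A$ is positive semidefinite. The derivative in the direction $f$ is $\partial_f$, the all-ones vector is $\one$, and $\ii=\sqrt{-1}$. An \emph{outcome} of a finitely supported random variable is a value that it takes with positive probability.

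\subsection{Interlacing Families}

We use the following consequence of \cite{MSS}.

\begin{theorem}\label{thm:interlacing}
Let $v_1,\dots,v_m$ be independent, finitely supported random vectors in $\C^d$, let $X=\sum_iv_iv_i^*$, and let $C\in\mathcal H_d$. Then $p(x)=\E\det(xI-C-X)$ is real rooted. For some outcome, $\lambda_{\max}(C+X)$ is at most the largest root of $p$. For some outcome, $\lambda_{\min}(C+X)$ is at least the smallest root of $p$.
\end{theorem}

\begin{proof}
After translating $x$ we may assume that $C\succeq0$. We can then absorb $C$ into $X$ by adding deterministic vectors. Real rootedness is \cite[Theorem 4.1 and Corollary 4.4]{MSS}. The characteristic polynomials of the outcomes, weighted by their probabilities, form an interlacing family \cite[Theorem 4.5]{MSS}, so the statement about the largest root follows from \cite[Theorem 3.4]{MSS}. The substitution $f(x)\mapsto(-1)^df(-x)$ preserves interlacing families and gives the statement about the smallest root.
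\end{proof}

\subsection{Hyperbolic Polynomials}

A real homogeneous polynomial $P$ on a finite-dimensional real vector space $\cE$ is \emph{hyperbolic} with respect to $\ee\in\cE$ if $P(\ee)>0$ and $\lambda\mapsto P(x+\lambda\ee)$ is real rooted for every $x\in\cE$. Its \emph{cone} is
\[
K=\{x\in\cE: P(x+\lambda\ee)>0\text{ for all }\lambda\ge0\}.
\]

\begin{theorem}[G\aa rding \cite{Garding}]\label{thm:garding}
The set $K$ is an open convex cone. It is the connected component of $\{P\ne0\}$ that contains $\ee$, and $P$ is hyperbolic with respect to every point of $K$.
\end{theorem}

In particular, a path that starts in $K$ can leave $K$ only at a zero of $P$. Call a real homogeneous polynomial \emph{admissible} if it is positive on $K$ and has no zeros in the tube $\cE+\ii K$. Theorem~\ref{thm:garding} implies that $P$ is admissible. The next lemma is standard.

\begin{lemma}\label{lem:admissible}
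Let $Q$ be admissible and let $f,g\in\overline K$. Then $\partial_fQ$ is either identically zero or admissible, and
\begin{equation}\label{eq:rayleigh}
Q\cdot\partial_f\partial_gQ\le\partial_fQ\cdot\partial_gQ\qquad\text{on }K.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi=\partial_fQ/Q$. For $z$ in the tube, the polynomial $s\mapsto Q(z+sf)$ has no root with $\im s\ge0$. As $\phi(z)$ is the sum of $-1/s$ over its roots, $\im\phi(z)\le0$.

Suppose that $\partial_fQ$ is not identically zero. Then $\phi$ is nonconstant, being homogeneous of degree $-1$. By the open mapping theorem, $\im\phi<0$ on the tube, so $\partial_fQ$ has no zeros there. For $x\in K$ we have $\phi(\ii x)=-\ii\phi(x)$, so $\phi(x)>0$. Hence $\partial_fQ$ is admissible.

For $x,g\in K$, the function $s\mapsto\im\phi(x+\ii sg)$ vanishes at $0$ and is nonpositive for $s>0$. Thus $\partial_g\phi(x)\le0$. This extends to $g\in\overline K$ by continuity, and it is \eqref{eq:rayleigh}.
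\end{proof}

Consequently, an iterated derivative of $P$ in directions from $\overline K$ is either identically zero or positive on $K$.

\subsection{Facts from Linear Algebra}

Every minor of $M+tvv^*$ is an affine function of $t$. Jacobi's formula says that $\partial_A\det(M)=\Tr(A\adj(M))$. For $A\succeq0$ and $Z\in\mathcal H_d$, define
\[
V_A(Z)=\Tr(AZ)A-AZA .
\]

\begin{lemma}\label{lem:V}
If $A\succeq0$ and $0\preceq Y\preceq Z$, then $0\preceq V_A(Y)\preceq V_A(Z)$.
\end{lemma}

\begin{proof}
With $Y'=A^{1/2}YA^{1/2}\succeq0$ we have $V_A(Y)=A^{1/2}(\Tr(Y')I-Y')A^{1/2}\succeq0$. Apply the same argument to $Z-Y$.
\end{proof}

For a Hermitian form $B$, let $n_+(B)$ be its number of positive eigenvalues. This is the largest dimension of a subspace on which $B$ is positive definite, so it does not increase when $B$ is pulled back by a linear map. The \emph{radical} of $B$ is the set of $\alpha$ with $B(\alpha,\cdot)=0$.

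\begin{lemma}\label{lem:inertia}
If $B$ is positive semidefinite on a subspace $U$ that meets the radical of $B$ only in $0$, then $\dim U\le n_+(B)$.
\end{lemma}

\begin{proof}
Otherwise $U$ contains a nonzero vector $\alpha$ in the span of the eigenvectors with nonpositive eigenvalues. As $B(\alpha,\alpha)\ge0$, this vector lies in the radical.
\end{proof}

\section{The Mixed Adjugate}\label{sec:adjugate}

Fix positive semidefinite matrices $A_1,\dots,A_m\in\mathcal H_d$. We work on the space $\cE=\mathcal H_d\times\R^m$, whose points we write as $x=(M,t)$, and we set $\ee=(I,0)$. We write $\partial_A$ for the derivative in the direction $(A,0)$, and $\partial_i$ for $\partial/\partial t_i$.

\begin{definition}
Let
\[
P(M,t)=\prod_{i=1}^m(1+t_i\partial_{A_i})\det(M),
\qquad
N(M,t)=\prod_{i=1}^m(1+t_i\partial_{A_i})\adj(M).
\]
We call $N:\cE\to\mathcal H_d$ the \emph{mixed adjugate} of $A_1,\dots,A_m$.
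\end{definition}

The polynomials $P$ and $N$ are homogeneous of degrees $d$ and $d-1$, and they are affine in each $t_i$. By Jacobi's formula, $\partial_AP=\Tr(AN)$. The mixed characteristic polynomial of \cite{MSS} is $\lambda\mapsto P(\lambda I,-\one)$, and its homogeneous form $P$ is due to Br\"and\'en \cite{Branden}.

The operator $1+t\partial_{vv^*}$ acts on minors as translation by $tvv^*$, and it is affine in $vv^*$. So if the $v_i$ are independent and $A_i=\E v_iv_i^*$, then
\begin{equation}\label{eq:expected}
P(M,t)=\E\det\Big(M+\sum_it_iv_iv_i^*\Big),
\end{equation}
and $N$ is the corresponding expected adjugate.

\begin{lemma}\label{lem:hyperbolic}
The polynomial $P$ is hyperbolic with respect to $\ee$. The closure of its cone $K$ contains every $(M,t)$ with $M\succeq0$ and $t\ge0$. The matrix $N(x)$ is positive definite for all $x\in K$.
\end{lemma}

\begin{proof}
We claim that $P(M,t)\ne0$ whenever $\im M=(M-M^*)/2\ii\succ0$ and $\im t_i\ge0$ for all $i$. This holds for $m=0$, since $Mw=0$ implies $\im(w^*Mw)=0$. Suppose that it holds for the polynomial $q$ of $A_1,\dots,A_{m-1}$. At such a point, $s\mapsto q(M+sA_m,t_1,\dots,t_{m-1})$ has no root with $\im s\ge0$. So $\phi=\partial_{A_m}q/q$ is either zero or in the open lower half plane. In the second case $-1/\phi$ also lies in the open lower half plane. In both cases $P=(1+t_m\phi)q\ne0$.

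The claim and $P(\ee)=1$ give hyperbolicity. If $M\succeq0$, $t\ge0$ and $\lambda>0$, then
\[
P(M+\lambda I,t)=\ii^{-d}P(\ii(M+\lambda I),\ii t)\ne0,
\]
so $(M,t)\in\overline K$. Finally, for $w\ne0$ the polynomial $w^*Nw=\partial_{ww^*}P$ equals $\|w\|^2$ at $\ee$. By Lemma~\ref{lem:admissible} it is positive on $K$.
\end{proof}

Let $\mathcal D$ be the real vector space of operators $c+\partial_f$ with $c\in\R$ and $f\in\cE$. For $x\in\cE$, define a Hermitian form $B_x$ on $\C^d\otimes_\R\mathcal D$ by
\[
B_x(u\otimes D,\,w\otimes D')=u^*(DD'N)(x)\,w .
\]
We call it the \emph{form of $N$ at $x$}, and we use the same term for any Hermitian matrix-valued polynomial in place of $N$. For $x\in K$, the form $B_x$ is positive definite on the $d$-dimensional subspace $\C^d\otimes1$. The main result of this section is that it has no other positive directions.

\begin{theorem}\label{thm:signature}
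For every $x\in K$, we have $n_+(B_x)=d$.
\end{theorem}

\begin{remark}
By taking a Schur complement, Theorem~\ref{thm:signature} says that $N$ is log-concave on $K$ in the sense of Nakano, a notion studied by Raufi \cite{Raufi} and Cordero-Erausquin \cite{CE}. For $m=0$ it is a form of the classical Hodge--Riemann relation in bidegree $(2,1)$, whose mixed version is due to Timorin \cite{Timorin}. We need it on the whole cone $K$, including points where the $t_i$ are negative. Our proof does not use these results.
\end{remark}

We first treat the case $m=0$.

\begin{lemma}\label{lem:base}
The form of $\adj$ at a positive definite matrix has at most $d$ positive eigenvalues.
\end{lemma}

\begin{proof}
For $C\succ0$ we have $\adj(CMC)=\det(C)^2\,C^{-1}\adj(M)C^{-1}$, so it suffices to consider the form $B$ at $I$. Put $D_Y=\partial_Y-\Tr(Y)$. From the expansion
\[
e^{-\Tr(Y)}\adj(I+Y)=I-Y+Y^2-\tfrac12\Tr(Y^2)I+O(\|Y\|^3)
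\]
we find that, at $I$,
\[
D_Y\adj=-Y,\qquad D_YD_{Y'}\adj=YY'+Y'Y-\Tr(YY')I .
\]
Every vector can be written as $\alpha=u_0\otimes1+\sum_{k\ge1}u_k\otimes D_{Y_k}$ with $Y_k\in\mathcal H_d$, and then
\[
B(\alpha,\alpha)=\Big\|u_0-\sum_{k\ge1}Y_ku_k\Big\|^2
+\sum_{k,l\ge1}u_k^*\big(Y_lY_k-\Tr(Y_kY_l)I\big)u_l .
\]
Let $T_{abc}=\sum_{k\ge1}(u_k)_a(Y_k)_{bc}$. The last sum equals
\[
\sum_{a,b,c}\left(\overline{T_{abc}}\,T_{bac}-|T_{abc}|^2\right)
=-\frac12\sum_{a,b,c}|T_{abc}-T_{bac}|^2\le0 .
\]
So $B$ is negative semidefinite on the subspace $u_0=\sum_kY_ku_k$, which has codimension $d$.
\end{proof}

A linear map $\ell:\cE\to\hat\cE$ induces the map $\ell_*(u\otimes(c+\partial_f))=u\otimes(c+\partial_{\ell f})$. By the chain rule, the form of a composition $\hat N\circ\ell$ at $x$ is the pullback under $\ell_*$ of the form of $\hat N$ at $\ell x$.

\begin{proof}[Proof of Theorem~\ref{thm:signature}]
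We show that $n_+(B_x)\le d$ by induction on $\sum_i\max(\rank A_i-1,0)$. Suppose first that every $A_i$ has rank at most one, and let $\ell(M,t)=M+\sum_it_iA_i$. Then $P=\det\circ\,\ell$ and $N=\adj\circ\,\ell$, and $K$ is the set of $x$ with $\ell x\succ0$. So the claim follows from Lemma~\ref{lem:base}.

Otherwise, we may assume that $\rank A_m\ge2$. Write $A_m=C_1+C_2$, where $C_1$ and $C_2$ are nonzero positive semidefinite matrices whose ranks add up to $\rank A_m$. Let $\hat P,\hat N,\hat K,\hat B,\hat\ee$ be the objects associated with $A_1,\dots,A_{m-1},C_1,C_2$. The induction hypothesis applies to this family.

Put $y=(M,t_1,\dots,t_{m-1})$. We write the arguments of $N$ as $(y,s)$ and those of $\hat N$ as $(y,s_1,s_2)$. There are polynomials $N_0,N_1,N_2,N_{12}$ in $y$ for which
\[
\hat N=N_0+s_1N_1+s_2N_2+s_1s_2N_{12},\qquad N=N_0+s(N_1+N_2).
\]
The same relations hold for $\hat P$ and $P$, with coefficients $P_0,P_1,P_2,P_{12}$. For a constant $a>0$, define
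\[
\ell_\pm(y,s)=(y,\;s\pm as,\;s\mp s/a),\qquad
D=a\,\partial_{s_1}+a^{-1}\partial_{s_2}.
\]
We have $D\hat N=aN_1+a^{-1}N_2+(as_2+s_1/a)N_{12}$. Substituting gives the two polynomial identities
\begin{equation}\label{eq:merge}
N=\tfrac12\big(\hat N\circ\ell_++\hat N\circ\ell_-\big),
\qquad
(D\hat N)\circ\ell_+=(D\hat N)\circ\ell_- .
\end{equation}

\emph{Choice of $a$.} Fix $x=(y,s)\in K$. We will choose $a$ so that both of the points $x_\pm=\ell_\pm x$ lie in $\hat K$. Let $\hat x=(y,s,s)$. The point $\hat x+\lambda\hat\ee$ is in $\hat K$ for large $\lambda$. On $\hat K$ we have $P_{12}=\partial_{s_1}\partial_{s_2}\hat P\ge0$. Hence, as long as $\lambda\ge0$ and $\hat x+\lambda\hat\ee\in\hat K$,
\[
\hat P(\hat x+\lambda\hat\ee)\ge P(x+\lambda\ee)\ge P(x)>0 .
\]
So this point cannot leave $\hat K$ as $\lambda$ decreases to $0$, and $\hat x\in\hat K$.

The polynomials $\partial_{s_k}\hat P$ equal $\Tr(C_k)>0$ at $\hat\ee$, so they are positive on $\hat K$. Choose $a$ with $a\,\partial_{s_1}\hat P(\hat x)=a^{-1}\partial_{s_2}\hat P(\hat x)$. Then, for $-1\le\theta\le1$,
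\[
\hat P(y,\,s+\theta as,\,s-\theta s/a)=\hat P(\hat x)-\theta^2s^2P_{12}(y)
\ge\hat P(\hat x)-s^2P_{12}(y)=P(x)>0 .
\]
Therefore $x_+,x_-\in\hat K$.

\emph{Counting positive directions.} Consider the direct sum
\[
\mathcal B=\tfrac12\big(\hat B_{x_+}\oplus\hat B_{x_-}\big).
\]
By induction, $n_+(\mathcal B)\le2d$. Define linear maps into its domain by
\[
J\alpha=\big((\ell_+)_*\alpha,\;(\ell_-)_*\alpha\big),\qquad
J'w=(w\otimes D,\;-w\otimes D)\quad\text{for }w\in\C^d .
\]
They have the following properties.
\begin{enumerate}
\item[(i)] $\mathcal B(J\alpha,J\alpha)=B_x(\alpha,\alpha)$, by the first identity in \eqref{eq:merge}.
\item[(ii)] $\mathcal B(J\alpha,J'w)=0$. Indeed, for $\alpha=u\otimes D'$ the left side is the value at $x$ of
\[
\tfrac12\,u^*D'\big[(D\hat N)\circ\ell_+-(D\hat N)\circ\ell_-\big]w,
\]
which vanishes by the second identity in \eqref{eq:merge}.
\item[(iii)] $\mathcal B(J'w,J'w)\ge0$, because $w^*(D^2\hat N)w=\partial_{ww^*}D^2\hat P\ge0$ on $\hat K$.
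\item[(iv)] If $w\ne0$, then $J'w$ is not in the radical of $\mathcal B$. Its pairing with $(w\otimes1,0)$ is half of the value of $\partial_{ww^*}D\hat P$ at $x_+$. At $\hat\ee$ this polynomial equals $\|w\|^2\Tr(C)-w^*Cw$, where $C=aC_1+a^{-1}C_2$. That number is positive because $\rank C\ge2$. So the polynomial is positive on $\hat K$.
\end{enumerate}
Let $U$ be a subspace on which $B_x$ is positive definite. For $\alpha\in U$ and $w\in\C^d$, properties (i)--(iii) give
\[
\mathcal B(J\alpha+J'w,\,J\alpha+J'w)\ge B_x(\alpha,\alpha)\ge0 .
\]
If $J\alpha+J'w$ lies in the radical, this forces $\alpha=0$, and then $w=0$ by (iv). Thus $JU+J'\C^d$ has dimension $\dim U+d$ and satisfies the hypotheses of Lemma~\ref{lem:inertia}. We conclude that $\dim U+d\le2d$.
\end{proof}

\section{The Matrix Barrier Argument}\label{sec:barrier}

This section proves the following theorem, in which the matrix $Z$ may be chosen freely. Theorem~\ref{thm:main} will follow by taking a multiple of the identity.

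\begin{theorem}\label{thm:Z}
Let $v_1,\dots,v_m$ be independent, finitely supported random vectors in $\C^d$, with $A_i=\E v_iv_i^*$ and $X=\sum_iv_iv_i^*$. Let $Z\succ0$.
\begin{enumerate}
\item[(a)] If $\Tr(A_iZ)<1$ for all $i$, then some outcome satisfies
\[
X-\E X\preceq Z^{-1}+\sum_{i=1}^m\frac{V_{A_i}(Z)}{1-\Tr(A_iZ)} .
\]
\item[(b)] Some outcome satisfies
\[
\E X-X\preceq Z^{-1}+\sum_{i=1}^mV_{A_i}(Z).
\]
\end{enumerate}
\end{theorem}

At a point $x=(M,t)\in K$, define
\[
G=\frac NP,\qquad H_i=\frac{\partial_iN}P,\qquad \eta_i=\frac{\partial_iP}P,\qquad L=M+\sum_it_iA_i .
\]
The positive definite matrix $G$ will serve as our barrier function.

\begin{lemma}\label{lem:local}
On $K$ we have $\eta_i\ge0$, $\;0\preceq H_i\preceq\eta_iG$, and $\eta_i=\Tr\big(A_i(G-t_iH_i)\big)$.
\end{lemma}

\begin{proof}
Since $w^*H_iw=\partial_i\partial_{ww^*}P/P$, the inequalities follow from Lemmas~\ref{lem:admissible} and~\ref{lem:hyperbolic}. Deleting the factor $1+t_i\partial_{A_i}$ from the definition of $P$ leaves $P-t_i\partial_iP$. Hence $\partial_iP=\partial_{A_i}(P-t_i\partial_iP)$, which is the last statement.
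\end{proof}

We now deduce the Dyson inequality from Theorem~\ref{thm:signature}.

\begin{theorem}\label{thm:dyson}
At every point of $K$,
\[
L\preceq G^{-1}+\sum_{i=1}^mR_i,
\qquad\text{where}\quad
R_i=t_i^2\big(\eta_iA_i-A_iGA_i+2t_iA_iH_iA_i\big).
\]
\end{theorem}

\begin{proof}
Apply $\prod_i(1+t_i\partial_{A_i})$ to the identity $M\adj(M)=\det(M)I$. The factor $M$ is linear, so the product rule gives $MN+\sum_it_iA_i(N-t_i\partial_iN)=PI$. Equivalently,
\begin{equation}\label{eq:first}
LN-\sum_it_i^2A_i\,\partial_iN=PI .
\end{equation}
Differentiating in $t_j$ gives
\begin{equation}\label{eq:second}
L\,\partial_jN-\sum_it_i^2A_i\,\partial_i\partial_jN=(\partial_jP)I-A_jN+2t_jA_j\,\partial_jN .
\end{equation}

Now fix $x\in K$ and $u\in\C^d$. With all coefficients evaluated at $x$, let
\[
\alpha=(L-G^{-1})u\otimes1-\sum_it_i^2A_iu\otimes\partial_i .
\]
By \eqref{eq:first} and $G^{-1}N=PI$, we have $B_x(\alpha,w\otimes1)=0$ for every $w$. So $\alpha$ is orthogonal to a $d$-dimensional subspace on which $B_x$ is positive definite. Theorem~\ref{thm:signature} then implies that $B_x(\alpha,\alpha)\le0$.

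It remains to compute this number. By \eqref{eq:second},
\[
B_x(\alpha,w\otimes\partial_j)=P\cdot u^*\big(\eta_jI-A_jG+2t_jA_jH_j-G^{-1}H_j\big)w .
\]
The adjoint of \eqref{eq:first} says that $\sum_jt_j^2H_jA_j=GL-I$. Therefore
\[
B_x(\alpha,\alpha)=-\sum_jt_j^2\,B_x(\alpha,A_ju\otimes\partial_j)
=P\cdot u^*\Big(L-G^{-1}-\sum_jR_j\Big)u .
\]
As $P(x)>0$ and $u$ is arbitrary, the theorem follows.
\end{proof}

The next lemma turns Theorem~\ref{thm:dyson} into a bound on roots.

\begin{lemma}\label{lem:continuity}
Let $t\in\R^m$, $Z\succ0$ and $W\in\mathcal H_d$, and put
\[
x_\lambda=\Big(Z^{-1}+W-\sum_it_iA_i+\lambda I,\;t\Big).
\]
Suppose that $\sum_iR_i(x_\lambda)\preceq W$ for every $\lambda>0$ such that $x_\lambda\in K$ and $G(x_\lambda)\preceq Z$. Then $x_\lambda\in K$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of $\lambda>0$ for which $x_\lambda\in K$ and $G(x_\lambda)\prec Z$. This set is open. It contains all large $\lambda$, because $G$ is homogeneous of degree $-1$. Suppose that $\Omega\ne(0,\infty)$, and let $\lambda_0$ be the largest positive number outside $\Omega$. For $\lambda>\lambda_0$,
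\[
\frac d{d\lambda}\log P(x_\lambda)=\Tr G(x_\lambda)\le\Tr Z .
\]
Thus $P(x_{\lambda_0})\ge e^{-\Tr Z}P(x_{\lambda_0+1})>0$. It follows that $x_{\lambda_0}\in K$, and $G(x_{\lambda_0})\preceq Z$ by continuity. At this point Theorem~\ref{thm:dyson} gives
\[
Z^{-1}+W+\lambda_0I=L\preceq G^{-1}+W .
\]
So $G(x_{\lambda_0})\prec Z$ and $\lambda_0\in\Omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}(a)]
Take $t=-\one$, and consider a point $(M,-\one)\in K$ at which $G\preceq Z$. By Lemma~\ref{lem:local}, $0\preceq G+H_i\preceq(1+\eta_i)Z$ and
\[
\eta_i=\Tr\big(A_i(G+H_i)\big)\le(1+\eta_i)\Tr(A_iZ).
\]
Hence $1+\eta_i\le1/(1-\Tr(A_iZ))$. Using Lemma~\ref{lem:V}, we obtain
\[
R_i=V_{A_i}(G+H_i)-A_iH_iA_i\preceq\frac{V_{A_i}(Z)}{1-\Tr(A_iZ)} .
\]
Let $W$ be the sum of the right sides. Lemma~\ref{lem:continuity} and \eqref{eq:expected} show that
\[
\E\det\big(\lambda I+Z^{-1}+W+\E X-X\big)>0\qquad\text{for all }\lambda>0 .
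\]
The claim follows from Theorem~\ref{thm:interlacing} with $C=-Z^{-1}-W-\E X$.
\end{proof}

For part (b) we take $t=\one$. The same argument then leaves an error that is cubic in the $A_i$. We remove it by subdividing the matrices in a way that preserves $\sum_iV_{A_i}$. For a family $\mathcal A=(A_1,\dots,A_m)$ with cone $K$, let
\[
\Lambda(\mathcal A)=\Big\{L\in\mathcal H_d:\Big(L-\sum_iA_i,\;\one\Big)\in K\Big\}.
\]

\begin{lemma}\label{lem:split}
If $\mathcal A'$ is obtained from $\mathcal A$ by replacing one matrix $A$ with two copies of $A/\sqrt2$, then $\Lambda(\mathcal A')\subseteq\Lambda(\mathcal A)$.
\end{lemma}

\begin{proof}
Say $A=A_m$, and let $q$ be the polynomial of $A_1,\dots,A_{m-1}$. The family $A_1,\dots,A_{m-1},A,A$ has polynomial $\hat P=(1+s_1\partial_A)(1+s_2\partial_A)q$. Let $\hat K$ be its cone. Given $L$, consider the path
\[
x(\theta)=\Big(L-\sum_{i<m}A_i-(s_1+s_2)A,\;1,\dots,1,\;s_1,s_2\Big),
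\qquad(s_1,s_2)=(\cos\theta,\sin\theta).
\]
Comparing the polynomials along the direction $\ee$, we see that $L\in\Lambda(\mathcal A')$ if and only if $x(\pi/4)\in\hat K$, and that $L\in\Lambda(\mathcal A)$ if and only if $x(0)\in\hat K$.

We have $(\partial_{s_1}-\partial_A)\hat P=-s_1\partial_A^2(1+s_2\partial_A)q$, and symmetrically for $s_2$. Therefore
\[
\frac d{d\theta}\hat P(x(\theta))=s_1s_2(s_2-s_1)\,\partial_A^3q
=s_1s_2(s_2-s_1)\,\partial_A\partial_{s_1}\partial_{s_2}\hat P .
\]
This is nonpositive when $0\le\theta\le\pi/4$ and $x(\theta)\in\hat K$. So if $x(\pi/4)\in\hat K$, then $\hat P$ does not decrease as $\theta$ goes down to $0$, and the path stays in $\hat K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}(b)]
For any family, consider a point $(M,\one)\in K$ at which $G\preceq Z$. Lemma~\ref{lem:local} gives $\eta_i\le\Tr(A_iZ)$ and $H_i\preceq\Tr(A_iZ)Z$. So, by Lemma~\ref{lem:V},
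\begin{equation}\label{eq:cubic}
R_i=V_{A_i}(G)-V_{A_i}(H_i)+A_iH_iA_i\preceq V_{A_i}(Z)+\Tr(A_iZ)\,A_iZA_i .
\end{equation}
Let $\mathcal A_k$ consist of $2^k$ copies of $2^{-k/2}A_i$ for each $i$, and let $W=\sum_iV_{A_i}(Z)$. For the family $\mathcal A_k$, the right sides of \eqref{eq:cubic} add up to
\[
W+2^{-k/2}\sum_i\Tr(A_iZ)\,A_iZA_i .
\]
Given $\lambda>0$, choose $k$ so that this is at most $W+(\lambda/2)I$. Lemma~\ref{lem:continuity} shows that $Z^{-1}+W+\lambda I$ belongs to $\Lambda(\mathcal A_k)$. By Lemma~\ref{lem:split}, it belongs to $\Lambda(\mathcal A_0)$. In view of \eqref{eq:expected},
\[
\E\det\big(\lambda I+Z^{-1}+W-\E X+X\big)>0\qquad\text{for all }\lambda>0 .
\]
So the polynomial in Theorem~\ref{thm:interlacing} with $C=Z^{-1}+W-\E X$ has no negative root, and $C+X\succeq0$ for some outcome.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition \eqref{eq:var} says that $\sum_iV_{A_i}(I)\preceq\sigma^2I$. For part (a), take $Z=I/(\sigma+\epsilon)$. Then $1-\Tr(A_iZ)\ge\sigma/(\sigma+\epsilon)$, so
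\[
Z^{-1}+\sum_i\frac{V_{A_i}(Z)}{1-\Tr(A_iZ)}
\preceq(\sigma+\epsilon)I+\frac1\sigma\sum_iV_{A_i}(I)\preceq(2\sigma+\epsilon)I .
\]
For part (b), take $Z=I/\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bernstein}]
Rescale the vectors so that $\sigma+\epsilon=1$. Let $Y_i=v_iv_i^*$, $A_i=\E Y_i$, and $c_i=1/(1-\|v_i\|^2)$, so that $0<c_i\le1/\sigma$. Reweight the distribution of $v_i$ by the density $c_i/\E c_i$. This does not change the set of outcomes. The new covariance matrix is $\tilde A_i=\E[c_iY_i]/\E c_i$, and $1-\Tr(\tilde A_i)=1/\E c_i>0$. Since $c_iY_i=Y_i+c_iY_i^2$,
\begin{align*}
\tilde A_i+\frac{V_{\tilde A_i}(I)}{1-\Tr(\tilde A_i)}
&=(\E c_i)(\tilde A_i-\tilde A_i^2)
=A_i+\E[c_iY_i^2]-(\E c_i)\tilde A_i^2\\
&=A_i+\E\big[c_i(Y_i-A_i)^2\big]-(\E c_i)(\tilde A_i-A_i)^2
\preceq A_i+\frac1\sigma\,\E(Y_i-A_i)^2 .
\end{align*}
By independence, $\sum_i\E(Y_i-A_i)^2=\E(X-\E X)^2\preceq\sigma^2I$. Apply Theorem~\ref{thm:Z}(a) to the reweighted vectors with $Z=I$. It gives an outcome with $X\preceq\sum_iA_i+(1+\sigma)I$, and $1+\sigma=2\sigma+\epsilon$.
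\end{proof}

\section{Weaver's Partition Problem}\label{sec:partition}

We now prove the upper bound in Theorem~\ref{thm:partition}. Let $u_1,\dots,u_m\in\C^d$ be nonzero vectors with $\sum_iu_iu_i^*=I$ and $\|u_i\|^2\le\delta$. We use the encoding of \cite{MSS}. Assign each $i$ independently to a uniformly random part $S_k$, and let $v_i=\sqrt r\,e_k\otimes u_i\in\C^r\otimes\C^d$. Then
\[
A_i=I_r\otimes u_iu_i^*,\qquad\sum_iA_i=I,\qquad
X=\bigoplus_{k=1}^r\;r\sum_{i\in S_k}u_iu_i^* .
\]
For these matrices we can estimate $R_i$ more precisely than before.

\begin{lemma}\label{lem:block}
Let $z>0$ satisfy $(r-2)\delta z<1$. Suppose that $x=(\rho I,-\one)\in K$ for some $\rho\in\R$, and that $G(x)\preceq zI$. Then, for all $i$,
\[
R_i(x)\preceq\frac{(r-1)\delta z}{1-(r-2)\delta z}\,A_i .
\]
\end{lemma}

\begin{proof}
Conjugation by $U\otimes I_d$, for a unitary $U$, fixes $\rho I$ and all of the $A_j$. So it fixes $G$ and $H_i$, which must have the form $I_r\otimes G'$ and $I_r\otimes H'$. Put $g=u_i^*G'u_i$ and $h=u_i^*H'u_i$. Then $0<g\le\delta z$ and $h\ge0$. Lemma~\ref{lem:local} gives $\eta_i=r(g+h)$, and therefore
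\[
R_i=\beta A_i,\qquad\text{where}\quad\beta=\eta_i-g-2h=(r-1)g+(r-2)h .
\]

To bound $h$, let $x'$ be the point obtained from $x$ by raising $t_i$ from $-1$ to $0$. It lies in $K$ by Lemma~\ref{lem:hyperbolic} and convexity. Let $D_k$ be the derivative in the direction $e_ke_k^*\otimes u_iu_i^*$. As $P$ is affine in $t_i$,
\[
P(x')=(1+\eta_i)P(x),\qquad D_kP(x')=(g+h)P(x)\quad\text{for all }k .
\]
We have $\partial_{A_i}=\sum_kD_k$. Also $D_1^2P=0$, since $D_1$ differentiates in a direction of rank one. Applying \eqref{eq:rayleigh} at $x'$, we get
\[
hP(x)=D_1\partial_iP(x)=\sum_{k=2}^rD_1D_kP(x')
\le(r-1)\frac{(g+h)^2}{1+r(g+h)}\,P(x).
\]
This rearranges to
\begin{equation}\label{eq:h}
h\le(g+h)\big((r-1)g-h\big)=g\beta-h^2 .
\end{equation}
In particular $h\le g\beta$, so $\beta\le(r-1)g+(r-2)g\beta$. Solving for $\beta$ and using $g\le\delta z$ proves the lemma.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:partition}]
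Let $\sigma=\sqrt{(r-1)\delta}$ and $1/z=\sigma+(r-2)\delta$. The coefficient in Lemma~\ref{lem:block} then equals $\sigma$. So Lemma~\ref{lem:continuity} applies with $t=-\one$, $Z=zI$ and $W=\sigma I$. By \eqref{eq:expected} and Theorem~\ref{thm:interlacing}, some partition has
\[
\|X\|\le1+1/z+\sigma=1+2\sqrt{(r-1)\delta}+(r-2)\delta .
\]
Dividing by $r$ completes the proof.
\end{proof}

\begin{remark}
For large $r$ it pays to keep the term $h^2$ in \eqref{eq:h}. The function $\psi(s)=s/((1+s)(r-1-s))$ is increasing on $[0,r-1)$, and \eqref{eq:h} implies that $h/g<r-1$ and $\psi(h/g)\le g$. So for $0<s<r-1$ and $z=\psi(s)/\delta$, we get $h\le sg$ and $\beta\le s+s^2\psi(s)$. Suppose that $\delta<1-1/r$, and take $s=\sqrt{(r-1)\delta/(1-\delta)}$. The same proof then shows that $\kappa_r(\delta)$ exceeds the lower bound of Theorem~\ref{thm:partition} by at most $s^2\psi(s)/r$. For fixed $\delta$ this is $O(1/r)$, as is the error in \eqref{eq:LR}.
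\end{remark}

\section{Lower Bounds}\label{sec:lower}

We first show that Theorem~\ref{thm:main} and Corollary~\ref{cor:bernstein} are optimal. The argument is of Alon--Boppana type: on a tree, the choice of signs has no effect on the spectrum.

\begin{proposition}\label{prop:sharp}
Let $\sigma,\epsilon,\gamma>0$. There are independent, finitely supported random vectors that satisfy \eqref{eq:var}, each of constant squared norm at most $\epsilon$, such that every outcome has
\[
\lambda_{\max}(X-\E X)\ge\epsilon+2\sigma-\gamma
\qquad\text{and}\qquad
\lambda_{\min}(X-\E X)\le\epsilon-2\sigma+\gamma .
\]
If $\sigma^2\le\epsilon$, they can be chosen with $\E X=I$.
\end{proposition}

The first inequality shows that $2\sigma+\epsilon$ cannot be decreased. The second shows the same for $2\sigma$, since it may be applied with $\epsilon$ as small as we like.

\begin{proof}
Let $k$ and $l$ be large, and let $n=\lfloor k\sigma^2/\epsilon^2\rfloor$. Take a finite bipartite graph with left degree $n$, right degree $k$, and girth greater than $4l+4$. Such graphs exist by \cite{FLSUW}. Index the coordinates by the left vertices. For each right vertex $i$, let
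\[
v_i=\sqrt{\epsilon/k}\;\sum_{j\sim i}\pm e_j ,
\]
with independent uniform signs. Then $A_i$ is $\epsilon/k$ times a coordinate projection of rank $k$. So $\E X=(n\epsilon/k)I$, and the left side of \eqref{eq:var} is $(n\epsilon^2/k)(1-1/k)I\preceq\sigma^2I$.

In every outcome, $X-\E X=(\epsilon/k)T$. Here $T$ is a signed adjacency matrix of the graph that joins two left vertices when they have a common neighbor. Fix a left vertex. The ball of radius $2l+1$ around it in the bipartite graph is a tree. By changing the signs of some coordinates and of some $v_i$, we may assume that all signs on this tree are positive.

For $1\le j\le l$, let $f_j$ be the normalized indicator vector of the left vertices at distance $2j$ from the center. In $T$, each of these vertices has $k-2$ neighbors at its own level, one at the previous level, and $(n-1)(k-1)$ at the next. Hence the compression of $T$ to the span of $f_1,\dots,f_l$ is tridiagonal, with diagonal entries $k-2$ and off-diagonal entries $\sqrt{(n-1)(k-1)}$. Its extreme eigenvalues are
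\[
k-2\pm2\sqrt{(n-1)(k-1)}\,\cos\frac\pi{l+1}.
\]
After multiplication by $\epsilon/k$, these tend to $\epsilon\pm2\sigma$ as $k,l\to\infty$.

If $\sigma^2\le\epsilon$, then $\E X\preceq I$. We can make $\E X=I$ by adding short deterministic vectors, which change neither $X-\E X$ nor the left side of \eqref{eq:var}.
\end{proof}

For partitions we use random projections. Let $U$ be a Haar distributed $m\times m$ unitary matrix, and let $\Pi=U\Pi_0U^*$, where $\Pi_0$ is a projection of rank $\lfloor qm\rfloor$. Write $\Pi_S$ for the principal submatrix indexed by $S$. We need two known facts.

The first is due to Wachter \cite{Wachter}; see also Collins \cite{Collins}. Suppose that $p,q>0$, $p+q<1$, and $|S|/m\to p$. Then the expected empirical eigenvalue distribution of $\Pi_S$ converges weakly to a law whose support has right endpoint
\[
b(p,q)=p+q-2pq+2\sqrt{p(1-p)q(1-q)} .
\]
The second is concentration of measure on the unitary group \cite{MM}. There is an absolute constant $c>0$ such that, if $F(U)$ is $a$-Lipschitz in the Frobenius norm, then $\PP[F\ge\E F+s]\le e^{-cms^2/a^2}$ for all $s>0$.

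\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:partition}]
Let $p=1/r$, and fix $0<q<\delta$ and $b'<b(p,q)$. For each set $S$ of size $\lceil m/r\rceil$, let
\[
F_S=\frac1m\sum_j\max\big(\lambda_j(\Pi_S)-b',\,0\big).
\]
Its expectation does not depend on $S$, and it tends to a positive limit as $m\to\infty$. By the Hoffman--Wielandt inequality, $F_S$ is a $2/\sqrt m$-Lipschitz function of $U$. So $F_S=0$ with probability $e^{-\Omega(m^2)}$. Each diagonal entry of $\Pi$ is $2$-Lipschitz and has mean at most $q$, so it exceeds $\delta$ with probability $e^{-\Omega(m)}$.

There are at most $2^m$ sets $S$. Hence, for large $m$, there is a projection $\Pi$ with diagonal entries at most $\delta$ and with $\|\Pi_S\|>b'$ whenever $|S|\ge m/r$. It is the Gram matrix of vectors $u_1,\dots,u_m\in\C^{\lfloor qm\rfloor}$ with $\sum_iu_iu_i^*=I$, and $\|\sum_{i\in S}u_iu_i^*\|=\|\Pi_S\|$. Every partition into $r$ parts has a part of size at least $m/r$, so $\kappa_r(\delta)\ge b'$. Now let $b'\to b(1/r,q)$ and then $q\to\delta$.
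\end{proof}

\section{Conclusion}

The estimates of Section~\ref{sec:barrier} can be stated without reference to random vectors. Let $A_1,\dots,A_m$ be positive semidefinite matrices of trace at most $\epsilon$ that sum to $I$ and satisfy \eqref{eq:var}. Then all roots of their mixed characteristic polynomial lie in
\[
[\,1-2\sigma,\;1+2\sigma+\epsilon\,].
\]

We leave two problems unresolved. The first is to control both ends of the spectrum with one outcome. The events in Theorem~\ref{thm:main} can be disjoint: take $d=m=1$, let $|v_1|^2$ equal $3\epsilon$ with probability $1/3$ and $0$ otherwise, and take $\sigma<\epsilon/2$. Under the hypotheses of Corollary~\ref{cor:bernstein}, however, we know of no obstruction to the bound $\|X-\E X\|\le2\sigma+\epsilon$.

The second is the exact value of $\kappa_r(\delta)$, for which Theorem~\ref{thm:partition} leaves a gap of order $\delta^{3/2}$. The proof of Theorem~\ref{thm:dyson} discards exactly one term, $B_x(\alpha,\alpha)$. A quantitative form of Theorem~\ref{thm:signature} might therefore narrow this gap.

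\end{document}
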